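\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,enumerate,mathrsfs}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hn}{\mathscr H^{n-1}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Serrin's theorem for arbitrary convex anisotropies]{Serrin's overdetermined theorem for arbitrary convex anisotropies within sets of finite perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the support function of an arbitrary convex body, possibly a polytope, and let $1<p<\infty$. We study the weak form of Serrin's overdetermined problem for the energy $\int H(Du)^p$ on a set $\Omega\subset\R^n$ of finite perimeter and finite volume. If $p>n$, we prove with no further hypothesis that a solution exists only when $\Omega$ is a finite union of equal Wulff shapes. If $p\le n$, we obtain the same conclusion under an integrability condition on the maximal density $\Theta$ of the perimeter. For the Laplacian, this replaces the hypothesis $\Theta\in L^\infty$ of Figalli and Zhang by $\Theta\in L^{(n-2)/(n-1)}$ when $n\ge3$, and by $\log\Theta\in L^1$ when $n=2$. The latter cannot be relaxed to weak $L^1$. In particular, the anisotropic Serrin conjecture of Dong and Zhang holds among Lipschitz domains for every positive convex integrand.
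\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. By a theorem of Serrin \cite{S1971}, of which Weinberger \cite{W1971} gave a second proof, balls are the only bounded $C^2$ domains $\Omega\subset\R^n$ in which the system
\begin{equation}\label{classical}
-\Delta u=1\ \text{ in }\Omega,\qquad u=0\ \text{ and }\ \partial_\nu u=-\cc\ \text{ on }\partial\Omega
\end{equation}
can be solved for some constant $\cc>0$. Here $\nu$ is the outer unit normal. This paper concerns the regularity that such a theorem requires of the domain and of the operator.

\subsection{Rough domains and the perimeter density}
If $\Omega$ has finite perimeter and $\partial^*\Omega$ is its reduced boundary (see \cite{M2012}), then \eqref{classical} has the weak form
\begin{equation}\label{weak}
u\in W^{1,2}(\R^n),\qquad u=0\ \text{ a.e. in }\R^n\setminus\Omega,\qquad \Delta u=\cc\,\Hn|_{\partial^*\Omega}-\one_\Omega\,dx .
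\end{equation}
The substitute for connectedness is \emph{indecomposability}: $\Omega$ cannot be split into two sets of positive measure whose perimeters add up to that of $\Omega$. We measure the roughness of $\Omega$ by the \emph{maximal density}
$$\Theta(x)=\sup_{0<r\le1}\frac{\Hn(B_r(x)\cap\partial^*\Omega)}{r^{n-1}},\qquad x\in\partial^*\Omega .$$
By De Giorgi's theorem, $\omega_{n-1}\le\Theta(x)<\infty$ for every $x\in\partial^*\Omega$, where $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$.

After the work of Vogel \cite{V1992} on $C^1$ domains and of Prajapat \cite{P1998} on domains with a corner or a cusp, the Lipschitz case was raised in \cite[Question 7.1]{HLL2024}. Figalli and Zhang \cite{FZ2025} settled it by proving that a bounded indecomposable set which satisfies \eqref{weak} and $\Theta\in L^\infty(\partial^*\Omega)$ is a ball. Other proofs for Lipschitz domains are due to Dong and Zhang \cite{DZ2025} and to Domingo-Pasarin and Ros-Oton \cite{DR2026}. For harmonic measure with a fixed pole, related symmetry theorems had been obtained by Lewis and Vogel; see \cite{LV2002}.

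Some hypothesis is needed: Zhang \cite{Z2026} constructed, in every dimension, bounded domains other than balls in which \eqref{weak} holds. He also proved rigidity among planar Jordan domains of Smirnov type. Our first result shows that $\Theta$ need not be bounded, or even integrable.

\begin{thm}\label{main thm}
Let $\Omega\subset\R^n$ be an indecomposable set of finite perimeter with $0<|\Omega|<\infty$. Assume that
$$\int_{\partial^*\Omega}\Theta^{\frac{n-2}{n-1}}\,d\Hn<\infty\quad\text{if }n\ge3,\qquad\qquad \int_{\partial^*\Omega}\log\Theta\,d\mathscr H^1<\infty\quad\text{if }n=2 .$$
If $u$ satisfies \eqref{weak}, then $\Omega$ coincides up to a null set with a ball $B_r(x_0)$, and $u(x)=\frac1{2n}(r^2-|x-x_0|^2)_+$.
\end{thm}

\subsection{General Wulff potentials}
Let $K\subset\R^n$ be a compact convex set with the origin in its interior. No smoothness, strict convexity or symmetry is assumed. The Wulff potential of $K$ and its dual are
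$$H(\xi)=\max_{y\in K}\xi\cdot y,\qquad H_*(y)=\max\{\xi\cdot y\colon H(\xi)\le1\},$$
so that $K=\{H_*\le1\}$. For $1<p<\infty$, set $p'=p/(p-1)$ and $V=\frac1pH^p$. As $V$ need not be differentiable, we let the flux be any measurable selection $z$ of the subdifferential $\partial V(Du)$. For $\cc>0$ we consider the system
\begin{equation}\label{system}
\begin{gathered}
u\in W^{1,p}(\R^n),\qquad u=0\ \text{ a.e. in }\R^n\setminus\Omega,\qquad z\in\partial V(Du)\ \text{ a.e.},\\
\Div z=\cc^{p-1}H(-\nu)\,\Hn|_{\partial^*\Omega}-\one_\Omega\,dx\quad\text{in }\mathscr D'(\R^n).
\end{gathered}
\end{equation}
If $H$ is differentiable away from the origin, then $\Div z$ is the anisotropic $p$-Laplacian of $u$. The model solution lives on a Wulff shape:
$$W_{x_0,\cc}=\{x\colon H_*(x_0-x)<n\cc^{p-1}\},\qquad T_{x_0,\cc}(x)=\frac n{p'}\Bigl(\cc^p-H_*\Bigl(\frac{x_0-x}n\Bigr)^{p'}\Bigr)_+ ,$$
with flux $z=(x_0-x)/n$ in $W_{x_0,\cc}$.

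For smooth domains and smooth uniformly convex $K$, rigidity was proved by Cianchi and Salani \cite{CS2009} and Wang and Xia \cite{WX2011} when $p=2$, and by Bianchini and Ciraolo \cite{BC2018} for all $p$. The isotropic $p$-Laplacian goes back to Garofalo and Lewis \cite{GL1989}. Two results treat \eqref{system} in rough domains, both for $p=2$ and uniformly convex $K$. Dong and Zhang \cite{DZ2025} assume that $K$ is $C^3$, that $\Omega$ has a small Lipschitz constant, and that $D^2u\in L^n$ and $|Du|\ge c_0>0$ near $\partial\Omega$. Figalli and Zhang \cite{FZ2026} assume that $K$ is $C^{2,\gamma}$, that $\Omega$ is bounded and indecomposable, and that $\partial^*\Omega$ is Ahlfors regular with a square-function bound on its $\beta$-numbers. This includes all Lipschitz domains.

The next theorem contains these two results, as well as Theorem~\ref{main thm}.

\begin{thm}\label{main thm 2}
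Let $K$ and $p$ be as above, and let $\Omega\subset\R^n$ be a set of finite perimeter with $0<|\Omega|<\infty$. Assume that
\begin{equation}\label{density}
\int_{\partial^*\Omega}\Theta^{\frac{n-p}{(n-1)(p-1)}}\,d\Hn<\infty\quad\text{if }p<n,\qquad\quad
\int_{\partial^*\Omega}\log\Theta\,d\Hn<\infty\quad\text{if }p=n .
\end{equation}
No condition is imposed if $p>n$. Then \eqref{system} has a solution if and only if, up to a null set, $\Omega$ is the union of finitely many disjoint Wulff shapes $W_{x_i,\cc}$ whose boundaries intersect pairwise in $\Hn$-null sets. In that case $u=\sum_iT_{x_i,\cc}$. If $\Omega$ is also indecomposable, there is only one Wulff shape.
\end{thm}

\begin{rem}\label{remarks}
We comment on the hypotheses and on the origin of the ideas in the proof.
\begin{enumerate}
\item By \cite{Z2026}, condition \eqref{density} cannot be dropped when $p=2$, in any dimension. For $n=p=2$ it is close to optimal: the planar counterexamples of \cite{Z2026} have $\log\Theta$ in weak $L^1$ (Appendix~\ref{app sharp}). We do not know whether \eqref{density} is optimal in the other cases.

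\item As in \cite{FZ2025,DZ2025,FZ2026}, we follow Weinberger's scheme and combine an upper bound for
$$P=V(Du)+\frac{u}{n(p-1)}$$
with a Pohozaev identity. From \cite{FZ2025,FZ2026} we also take the use of linear growth and blow-ups at reduced boundary points, and of finite differences along dilations. However, in our setting there is no linearized operator, and hence no Green's function. When $p\le n$, we do not even know in advance that $u$ is continuous.

\item The main step is to bound $P$ by means of a regularized Hamilton--Jacobi flow $\partial_tv=F(P[v])$ starting from $u$. This flow preserves subsolutions, and an energy comparison then bounds $\int_\Omega F(P)$ by the rate at which $v$ rises on $\partial^*\Omega$. The Hopf--Lax semigroup has been used in a similar way, as a substitute for Bochner's formula, on nonsmooth metric spaces; see \cite{ZZ2012,MS2021}.

We take $F$ to grow as slowly as a refined Kato inequality allows. This gives the exponent in \eqref{density}, which for $p=2$ is the Stein--Weiss exponent \cite{SW1960}, and it makes $F$ bounded when $p>n$. Powers of $P$-functions also occur in classification results for critical equations \cite{CFP2024}, and the threshold $p=n$ is familiar from the study of $p$-harmonic measure \cite{LNV2013}.
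\end{enumerate}
\end{rem}

\subsection{The conjecture of Dong and Zhang}
In analogy with Maggi's conjecture \cite{M2018} on critical points of the anisotropic perimeter, Dong and Zhang \cite[Section 1.3]{DZ2025} conjectured that for $p=2$ and every positive convex integrand, only Wulff shapes solve \eqref{system}. They proposed this among indecomposable sets of finite perimeter and finite volume, or at least among Lipschitz domains. The first version was disproved in \cite{Z2026}. The second was proved in \cite{FZ2026} for uniformly convex $K$ of class $C^{2,\gamma}$.

A Lipschitz domain is indecomposable and has bounded $\Theta$. Therefore Theorem~\ref{main thm 2} proves the second version in full, crystalline integrands included. It also shows that the first version becomes true when the exponent $2$ is replaced by any $p>n$.

\medskip
Section~\ref{sec prelim} contains the basic properties of solutions and a growth estimate. In Section~\ref{sec P} we bound $P$ and deduce that $u$ is Lipschitz. In Section~\ref{sec blowup} we identify the blow-ups of $u$. The two theorems are proved in Section~\ref{sec proof}. Appendix~\ref{app approx} gives an approximation lemma, and Appendix~\ref{app sharp} treats the planar examples.

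\section{Preliminaries}\label{sec prelim}

From now on, $\Omega$ has finite perimeter, $0<|\Omega|<\infty$, and $(u,z)$ solves \eqref{system}. Condition \eqref{density} is not used in this section. We write
$$\mu=\cc^{p-1}H(-\nu)\Hn|_{\partial^*\Omega},\qquad \kappa=\frac1{n(p-1)},\qquad P=V(Du)+\kappa u,\qquad u_{x,t}(y)=\frac{u(x+ty)}t .$$
Constants $C$ may depend on $n,p,K,\cc,\Omega$ and $u$, but not on points, scales or sequence indices.

The Legendre transform of $V$ is $V^*=\frac1{p'}H_*^{p'}$. The function
$$\mathcal B(\xi,\zeta)=V(\xi)+V^*(\zeta)-\xi\cdot\zeta$$
is nonnegative and convex in each variable, and
\begin{equation}\label{fenchel}
\zeta\in\partial V(\xi)\iff\mathcal B(\xi,\zeta)=0\iff\xi\cdot\zeta=H(\xi)^p=H_*(\zeta)^{p'} .
\end{equation}
We also use that $\xi\cdot y\le H(\xi)H_*(y)$ and that $H(DH_*)=1$ a.e.

By \eqref{fenchel}, $z=0$ a.e. outside $\Omega$ and $z\in L^1\cap L^{p'}$. For a Sobolev function, $\Hn$-a.e. point is a Lebesgue point. Mollifying and cutting off, we therefore obtain
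\begin{equation}\label{test}
\int z\cdot D\varphi\,dx=\int_\Omega\varphi\,dx-\int\varphi\,d\mu
\end{equation}
for the precise representative of any bounded $\varphi\in W^{1,p}_\loc(\R^n)$ with $D\varphi\in L^p+L^\infty$. Since $\R^n\setminus\Omega$ has density $1/2$ on $\partial^*\Omega$, the precise representative of $u$ vanishes $\mu$-a.e.

\begin{lem}\label{basic}
We have $0\le u\le M:=\|u\|_{L^\infty}<\infty$ and
\begin{equation}\label{energy}
\int H(Du)^p\,dx=\int u\,dx .
\end{equation}
Up to a null set, $\Omega$ is bounded and equals $\{u>0\}$. Moreover,
\begin{equation}\label{mu eps}
\epsilon^{-1}H(Du)^p\one_{\{u<\epsilon\}}\,dx\rightharpoonup\mu\qquad\text{as }\epsilon\to0 .
\end{equation}
\end{lem}

\begin{proof}
With $\varphi=\min\{u_-,1\}$, the left side of \eqref{test} is nonpositive, so $u\ge0$. For $s\ge0$, truncations of $(u-s)_+$ give
$$\int_{\{u>s\}}H(Du)^p\,dx=\int(u-s)_+\,dx=:I(s),$$
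which contains \eqref{energy}. The Sobolev and H\"older inequalities yield $I(s)\le C|\{u>s\}|^{\frac1n+\frac1{p'}}I(s)^{\frac1p}$, that is, $I\le C(-I')^{1+p'/n}$. Hence $I$ vanishes at a finite level, and $u$ is bounded.

Next take $\varphi=\eta\min\{u/\epsilon,1\}$ with $\eta\in C_c^1(\R^n)$. Since $z=0$ a.e. on $\{u=0\}$,
$$\lim_{\epsilon\to0}\frac1\epsilon\int_{\{u<\epsilon\}}\eta H(Du)^p\,dx=\int_{\{u>0\}}\eta\,dx-\int z\cdot D\eta\,dx=\int\eta\,d\mu-\int_{\Omega\cap\{u=0\}}\eta\,dx .$$
The limit is nonnegative for $\eta\ge0$, and $\mu$ is singular. Thus $|\Omega\cap\{u=0\}|=0$ and \eqref{mu eps} holds.

Finally, set $Y(s)=\int_{\Omega\setminus B_s}(1+H(Du)^p)\,dx$. For $0<h\le1$ let $\eta_s(x)=\min\{(|x|-s)_+/h,1\}$. Testing with $\eta_s$ gives $\int\eta_s\,d\mu\le CY(s)/h$, so the total variation of $\eta_s\one_\Omega$ is at most $CY(s)/h$. Testing with $\eta_{s+h}^pu$, and then applying the Sobolev inequality to $\eta_s\one_\Omega$, we get
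$$Y(s+2h)\le Ch^{-p}|\Omega\setminus B_{s+h}|\le Ch^{-p}\bigl(Y(s)/h\bigr)^{\frac n{n-1}} .$$
Since $Y(s)\to0$ as $s\to\infty$, De Giorgi's iteration with $h=2^{-j}$ gives $Y(s+4)=0$ for large $s$.
\end{proof}

We need two facts from De Giorgi's theory, neither of which requires any regularity of $V$; see \cite[Chapter 7]{G2003} and \cite{DT1984}. First, nonnegative local minimizers of $\int V(Dv)\,dx$ satisfy the Harnack inequality and interior H\"older estimates, with constants depending on $n,p,K$. Second, suppose that $v\in W^{1,p}_\loc(U)$ and that a vector field $a$ satisfies
\begin{equation}\label{structure}
a\cdot Dv\ge\Lambda^{-1}|Dv|^p-\Lambda,\qquad|a|\le\Lambda(1+|Dv|^{p-1}),\qquad\Div a\ge-\Lambda\quad\text{in }U .
\end{equation}
Then, for $B_{2r}\subset\subset U$ with $r\le1$ and for $s\in\R$,
$$\esssup_{B_r}(v-s)\le C(n,p,\Lambda)\Bigl[\Bigl(r^{-n}\int_{B_{2r}}(v-s)_+^p\,dx\Bigr)^{1/p}+r\Bigr].$$
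Applying this estimate on small balls gives the following form of Hartogs' lemma.

\begin{lem}\label{hartogs}
Let $(v_j,a_j)$ satisfy \eqref{structure} with a common $\Lambda$, and let $v_j\to v$ in $L^p_\loc(U)$. If $g$ is continuous and $v\le g$ a.e., then $\limsup_j\esssup_E(v_j-g)\le0$ for every compact $E\subset U$.
\end{lem}

The next lemma controls the growth of $u$ at a boundary point by the value of $\Theta$ at that point alone.

\begin{lem}\label{growth}
For $x\in\partial^*\Omega$, let $M_x(r)=\esssup_{B_r(x)}u$. There is a constant $C_0$, independent of $x$, such that
$$\sup_{r>0}\frac{M_x(r)}r\le C_0\,\Theta(x)^{\frac1{p-1}}\qquad\text{and}\qquad\limsup_{r\to0}\frac{M_x(r)}r\le C_0 .$$
\end{lem}

\begin{proof}
Set $\vartheta_x(r)=\sup_{0<s\le r}\bigl(s^{1-n}\Hn(B_s(x)\cap\partial^*\Omega)\bigr)^{1/(p-1)}$. Call a pair $(x,r)\in\partial^*\Omega\times(0,1]$ \emph{$N$-bad} if
$$M_x(r/4)>\tfrac18M_x(r)\qquad\text{and}\qquad M_x(r)>Nr\,\vartheta_x(r).$$
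By the Harnack and H\"older estimates, there is $\rho\in(0,1/4)$ such that every local minimizer $v\colon B_1\to[0,1]$ of $\int V(Dv)\,dx$ with $\sup_{B_{1/4}}v\ge1/8$ satisfies
\begin{equation}\label{harnack}
\inf_{B_{1/4}}v\ge2\rho,\qquad\sup_{B_\rho}v\le2\inf_{B_\rho}v .
\end{equation}
We claim that, for some $N$,
\begin{equation}\label{bad}
(x,r)\text{ is $N$-bad}\ \Longrightarrow\ (x,\rho r)\text{ is $N$-bad and }|B_{r/4}(x)\setminus\Omega|\le\tfrac14|B_{r/4}| .
\end{equation}

Suppose that \eqref{bad} fails for $N=j$ at $(x_j,r_j)$, for every $j$. Put $M_j=M_{x_j}(r_j)$ and, in $B_1$,
$$v_j(y)=\frac{u(x_j+r_jy)}{M_j},\qquad\zeta_j(y)=\Bigl(\frac{r_j}{M_j}\Bigr)^{p-1}z(x_j+r_jy)\in\partial V(Dv_j(y)).$$
Then $0\le v_j\le1$, $\Div\zeta_j\ge-C$ and $|\Div\zeta_j|(B_1)\le Cj^{1-p}$. By Caccioppoli's inequality, $v_j$ is bounded in $W^{1,p}_\loc(B_1)$. Along a subsequence, $v_j\to v$ weakly in $W^{1,p}_\loc$ and strongly in $L^p_\loc$, while $\zeta_j\rightharpoonup\zeta$ in $L^{p'}_\loc$ with $\Div\zeta=0$. For $0\le\eta\in C_c^1(B_1)$,
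$$\int\eta\,\zeta_j\cdot Dv_j\,dy=-\int v_j\,\zeta_j\cdot D\eta\,dy+o(1)\to\int\eta\,\zeta\cdot Dv\,dy .$$
Lower semicontinuity now gives $\mathcal B(Dv,\zeta)=0$ a.e., so $v$ is a local minimizer. In particular $v$ is continuous, and Lemma~\ref{hartogs} shows that $\esssup_{B_s}v_j\to\sup_{B_s}v$ for every $s<1$. Hence \eqref{harnack} applies to $v$. For large $j$ it yields
$$M_{x_j}(\rho r_j/4)>\tfrac18M_{x_j}(\rho r_j),\qquad M_{x_j}(\rho r_j)\ge\rho M_j>j\rho r_j\,\vartheta_{x_j}(\rho r_j),$$
and also $|B_{1/4}\cap\{v_j=0\}|\to0$. This contradicts the choice of $(x_j,r_j)$, and proves \eqref{bad}.

Since $\Omega$ has density $1/2$ on $\partial^*\Omega$, iterating \eqref{bad} shows that no pair is $N$-bad. Therefore
$$\frac{M_x(r/4)}{r/4}\le\max\Bigl\{\frac12\,\frac{M_x(r)}r,\ 4N\vartheta_x(r)\Bigr\}\qquad\text{for }0<r\le1 .$$
Both assertions follow, because $M_x\le M$, $\vartheta_x(r)\le\Theta(x)^{1/(p-1)}$ for $r\le 1$, and $\vartheta_x(r)$ decreases to $\omega_{n-1}^{1/(p-1)}$ as $r\to0$.
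\end{proof}

\section{The bound for the $P$-function}\label{sec P}

We assume \eqref{density} from now until the end of Section~\ref{sec proof}.

\begin{prop}\label{P bound}
Let $\ell>0$, and suppose that for every $R>0$ the functions
$$\mathcal E_{t,R}(x)=\esssup_{y\in B_R}\bigl(u_{x,t}(y)-\ell H_*(y)\bigr)_+$$
tend to zero in $\mu$-measure as $t\to0$. Then $P\le\max\{\ell^p/p,\ \kappa M\}$ a.e.
\end{prop}

In the proof we regard $u$, $z$ and $\mu$ as defined on a flat torus $\T$, so large that the periodic copies of $\Omega$ are at distance at least $2$ from each other. Functions on $\T$ are identified with periodic functions on $\R^n$. Lemma~\ref{growth} remains true for the periodic $u$, after enlarging $C_0$. The following lemma is proved in Appendix~\ref{app approx}.

\begin{lem}\label{approx}
There are $V_k\in C^\infty(\R^n)$ and $u_k\in C^\infty(\T)$ with the following properties.
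\begin{enumerate}[\rm(a)]
\item $V_k\ge0$, $DV_k(0)=0$, $D^2V_k>0$, and $V_k=\frac1pH_k^p$ on $\{|\xi|\ge1/k\}$, where the $H_k$ are Wulff potentials converging to $H$ uniformly on $\mathbb S^{n-1}$.
\item $u_k>0$, $\Div DV_k(Du_k)\ge-1$, and $u_k\to u$ in $L^p(\T)$.
\end{enumerate}
\end{lem}

By (a) and convexity, there are $\delta_k\to0$ such that
\begin{equation}\label{Vk}
|V_k(\xi)-V(\xi)|+|DV_k(\xi)\cdot\xi-H(\xi)^p|\le\delta_k(1+|\xi|^p),\qquad|DV_k(\xi)|\le C(1+|\xi|^{p-1}).
\end{equation}
In particular, Lemma~\ref{hartogs} applies to the sequence $u_k$.

\begin{proof}[Proof of Proposition~\ref{P bound}]
Fix $b>\max\{\ell^p/p,\kappa M\}$. We show that $P\le b$ a.e. Constants may now depend on $b$ and $\ell$.

\medskip\noindent\emph{Step 1: The flow.}
Let $\chi$ be a smooth nondecreasing function which vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Set
$$m=\frac n{(n-1)p'},\qquad F(s)=\int_0^s\chi(\tau-b)\,\tau^{-m}\,d\tau\quad(s\ge0).$$
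Then $F$ is smooth, nondecreasing and Lipschitz, it vanishes exactly on $[0,b]$, and
\begin{equation}\label{F concave}
sF''(s)\ge-mF'(s).
\end{equation}
Note that $p'(1-m)=\frac{n-p}{(n-1)(p-1)}$. So $F$ is bounded if $p>n$ and grows logarithmically if $p=n$, and in all cases \eqref{density} gives
\begin{equation}\label{F integrable}
F(C\Theta^{p'})\in L^1(\mu)\qquad\text{for every }C>0 .
\end{equation}
This is the only use of \eqref{density} in the paper. Since $p(1-m)<1$, we also have $F(s)\le Cs^{1/p}$. It follows that
\begin{equation}\label{F quadratic}
F(V(\xi)+\kappa s)\le C\bigl[(H(\xi)-\ell)_+^2+s\bigr]\qquad\text{for }\xi\in\R^n,\ 0\le s\le M+1,
\end{equation}
because the left side is at most $C(1+H(\xi))$ and vanishes when the bracket is small.

Fix $\gamma\in(0,1)$ with $\kappa(M+2\gamma)\le b$, and choose $\epsilon_k>0$ with $\epsilon_k(1+\sup_{B_k}|D^2V_k|)\le1/k$. We only consider $k$ so large that $\epsilon_k\le\gamma/2$, that $V_k<\kappa\gamma$ on $\overline B_{1/k}$, and that $u_k\le M+\gamma/2$. The last condition can be met by Lemma~\ref{hartogs}. Let $v_k$ solve
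\begin{equation}\label{flow}
\partial_tv_k=\epsilon_k\bigl(1+\Div DV_k(Dv_k)\bigr)+F(P_k)\quad\text{in }\T\times[0,1],\qquad v_k(\cdot,0)=u_k,
\end{equation}
where $P_k=V_k(Dv_k)+\kappa v_k$. Comparison with $\min u_k$ and with the solution $M+\gamma/2+\epsilon_kt$ gives the a priori bound
\begin{equation}\label{v bounds}
0<v_k\le M+\gamma .
\end{equation}
Each directional derivative of $v_k$ solves a linear parabolic equation whose zeroth-order coefficient is $\kappa F'(P_k)$, so $|Dv_k|\le C\|Du_k\|_{L^\infty}$. These bounds persist if the nonlinearities are modified for larger gradients so that \eqref{flow} is uniformly parabolic with a bounded lower-order term. Hence \eqref{flow} has a solution which is smooth on $\T\times[0,1]$, by the classical theory \cite[Chapter V]{LSU1968}.

\medskip\noindent\emph{Step 2: The flow preserves subsolutions.}
Fix $k$ and write
$$v=v_k,\qquad a=DV_k(Dv),\qquad A=D^2V_k(Dv),\qquad L=\Div(AD\,\cdot\,),\qquad w=1+\Div a .$$
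We claim that $w\ge0$. This holds at $t=0$, and
$$\partial_tw=L\partial_tv=\epsilon_kLw+LF(P_k),\qquad LF(P_k)=F'(P_k)\,LP_k+F''(P_k)\,ADP_k\cdot DP_k .$$
Where $P_k\le b$, we have $LF(P_k)=0$.

Where $P_k>b$, \eqref{v bounds} gives $V_k(Dv)>\kappa\gamma$. Thus $|Dv|>1/k$, and $V_k$ is $p$-homogeneous near $Dv$. In particular $ADv=(p-1)a$ and $a\cdot Dv=pV_k(Dv)$. Consider the symmetric matrix
$$S=A^{1/2}D^2v\,A^{1/2}+\frac1n\,\mathrm{Id},\qquad\tr S=w,$$
with Hilbert--Schmidt norm $|S|$ and operator norm $\|S\|$. Since $Da=AD^2v$ and $DP_k=D^2v\,a+\kappa Dv$,
$$ADP_k=(Da)\,a+\frac an=A^{1/2}SA^{-1/2}a .$$
Taking the divergence, we find
$$LP_k=\tr\bigl((Da)^2\bigr)+a\cdot Dw+\frac{w-1}n=|S|^2+a\cdot Dw-\frac wn .$$
Moreover $|A^{-1/2}a|^2=p'V_k(Dv)\le p'P_k$, because $v>0$. Hence $ADP_k\cdot DP_k\le p'P_k\|S\|^2$, and \eqref{F concave} gives
$$LF(P_k)\ge F'(P_k)\Bigl(|S|^2-\frac n{n-1}\|S\|^2+a\cdot Dw-\frac wn\Bigr).$$
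Every eigenvalue $\lambda$ of $S$ satisfies
$$|S|^2\ge\lambda^2+\frac{(w-\lambda)^2}{n-1}\ge\frac n{n-1}\lambda^2-2|S||w| .$$
For fixed $k$ the matrix $S$ is bounded. We conclude that, on all of $\T\times[0,1]$,
$$\partial_tw\ge\epsilon_kLw+F'(P_k)\,a\cdot Dw-C_k|w| ,$$
and the claim follows from the maximum principle.

\medskip\noindent\emph{Step 3: Comparison of energies.}
By Step 2, $\partial_tv_k\ge F(P_k)\ge0$ and $\int_\T a\cdot Dv_k=\int_\T(1-w)v_k\le\int_\T v_k$. By \eqref{Vk} and \eqref{v bounds}, the functions $v_k(t)$ are therefore bounded in $W^{1,p}(\T)$, and
\begin{equation}\label{energy v}
\int_\T H(Dv_k(t))^p\,dx\le\int_\T v_k(t)\,dx+o(1).
\end{equation}
Here and in the rest of this step, $o(1)\to0$ as $k\to\infty$, uniformly in $t\in[0,1]$. Integrating \eqref{flow} gives
\begin{equation}\label{mass}
\int_\T|v_k(t)-u_k|\,dx=\int_\T(v_k(t)-u_k)\,dx=\epsilon_kt|\T|+\int_0^t\!\!\int_\T F(P_k)\,dx\,ds\le Ct .
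\end{equation}

Let $k_j\to\infty$ and $s_j\to0$. By \eqref{mass}, $v_{k_j}(s_j)\to u$ in $L^1$ and weakly in $W^{1,p}$. By convexity, any weak $L^p$ limit of $H(Dv_{k_j}(s_j))$ is at least $H(Du)$. On the other hand, \eqref{energy v} and \eqref{energy} give $\limsup_j\|H(Dv_{k_j}(s_j))\|_{L^p}\le\|H(Du)\|_{L^p}$. Hence $H(Dv_{k_j}(s_j))\to H(Du)$ strongly in $L^p$, and $P_{k_j}(s_j)\to P$ in $L^1$. As $F$ is Lipschitz, this shows that
\begin{equation}\label{continuity}
\lim_{t\to0}\ \limsup_{k\to\infty}\ \sup_{0\le s\le t}\|F(P_k(s))-F(P)\|_{L^1(\T)}=0 .
\end{equation}

We now test \eqref{test} with $v_k(t)-u$, and use $z\in\partial V(Du)$, \eqref{energy v} and \eqref{energy}:
\begin{align*}
p\int_\Omega(v_k(t)-u)\,dx-p\int v_k(t)\,d\mu&=p\int_\T z\cdot(Dv_k(t)-Du)\,dx\\
&\le\int_\T\bigl(H(Dv_k(t))^p-H(Du)^p\bigr)\,dx\le\int_\T(v_k(t)-u)\,dx+o(1).
\end{align*}
By $\partial_tv_k\ge F(P_k)$ and \eqref{mass}, this implies
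$$\int_0^t\Bigl(p\int_\Omega F(P_k)\,dx-\int_\T F(P_k)\,dx\Bigr)ds\le p\int v_k(t)\,d\mu+o(1).$$
Set $\bar v(x,t)=\limsup_kv_k(x,t)$. We let $k\to\infty$, using Fatou's lemma and \eqref{v bounds}, then divide by $t$ and apply \eqref{continuity}. Since $F(P)=0$ outside $\Omega$, we obtain
\begin{equation}\label{key}
\int_\Omega F(P)\,dx\le p'\liminf_{t\to0}\int\frac{\bar v(x,t)}t\,d\mu(x).
\end{equation}

\medskip\noindent\emph{Step 4: Barriers.}
Let $t\le1$. We call a smooth function $\psi$ on $\R^n\times[0,t]$ a \emph{barrier} if it tends to $+\infty$ at spatial infinity uniformly in time, if $\psi(\cdot,0)\ge u+\delta$ a.e. for some $\delta>0$, and if
$$\partial_s\psi>F\bigl(V(D\psi)+\kappa\psi\bigr)\qquad\text{on the compact set }Z=\{0\le\psi\le M+1\}.$$
If $\psi$ is a barrier, then $v_k<\psi$ for large $k$. At time zero this follows from Lemma~\ref{hartogs} and \eqref{v bounds}. A first touching point would lie in $Z$ and would satisfy
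$$\partial_s\psi\le\epsilon_k\bigl(1+\tr(D^2V_k(D\psi)D^2\psi)\bigr)+F\bigl(V_k(D\psi)+\kappa\psi\bigr).$$
This is impossible for large $k$, because the right side converges to $F(V(D\psi)+\kappa\psi)$ uniformly on $Z$. Thus $\bar v\le\psi$.

Fix $x\in\partial^*\Omega$ and put $\theta(x)=C_0\Theta(x)^{1/(p-1)}$. By Lemma~\ref{growth}, $u(x+y)\le\theta(x)|y|$ for a.e. $y$. For a suitable $C_1$ independent of $x$ and for every $\delta>0$, the function
$$\psi(x+y,s)=\theta(x)\sqrt{|y|^2+\delta^2}+\delta+s\bigl(F(C_1\Theta(x)^{p'})+\delta\bigr)$$
is a barrier. Letting $\delta\to0$, we get
\begin{equation}\label{domination}
0\le\frac{\bar v(x,t)}t\le F\bigl(C_1\Theta(x)^{p'}\bigr).
\end{equation}

Next let $\tau\in(0,1)$, $R>0$ and $t\le\min\{\tau^2,1/R\}$, and suppose that $\theta(x)\le\tau R$ and $\mathcal E_{t,R}(x)\le\tau$. Treating $|y|<Rt$ and $|y|\ge Rt$ separately, we see that
$$u(x+y)\le\ell H_*(y)+\tau t\,q(y)\quad\text{for a.e. }y,\qquad\text{where }q(y)=1+\frac{|y|^2}{t^2}.$$
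Mollifying $H_*$ with an even kernel gives a smooth $h$ with $H_*\le h\le H_*+\tau t$ and $H(Dh)\le1$. Set
$$\psi(x+y,s)=\ell h(y)+\tau(2t+s)\,q(y),\qquad0\le s\le t .$$
Then $\psi(\cdot,0)\ge u+\tau t$ and $\partial_s\psi=\tau q$. Also $(H(D\psi)-\ell)_+^2\le C\tau^2q$ and $0\le\psi\le Ctq\le C\tau^2q$. By \eqref{F quadratic}, $\psi$ is a barrier once $\tau$ is below a constant independent of $x$, $t$ and $R$. In that case $\bar v(x,t)\le(\ell+3)\tau t$. So for small $\tau$ the hypothesis gives
$$\limsup_{t\to0}\mu\bigl(\{\bar v(\cdot,t)>(\ell+3)\tau t\}\bigr)\le\mu(\{\theta>\tau R\}),$$
and the right side tends to zero as $R\to\infty$. Hence $\bar v(\cdot,t)/t\to0$ in $\mu$-measure. By \eqref{domination}, \eqref{F integrable} and dominated convergence, the right side of \eqref{key} is zero. Thus $F(P)=0$ a.e., that is, $P\le b$.
\end{proof}

By the second assertion of Lemma~\ref{growth}, the hypothesis of Proposition~\ref{P bound} holds as soon as $\ell H_*(y)\ge C_0|y|$ for all $y$. Hence $u$ is Lipschitz and $z$ is bounded. We return to $\R^n$ and, from now on, take $\Omega$ to be the bounded open set $\{u>0\}$. Testing \eqref{test} with cutoff functions gives
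\begin{equation}\label{upper}
\mu(B_r(y))\le Cr^{n-1}\qquad\text{for all }y\in\R^n,\ r>0 .
\end{equation}

\section{Blow-ups at the reduced boundary}\label{sec blowup}

To apply Proposition~\ref{P bound} with the sharp value $\ell=\cc$, we must identify the blow-ups of $u$. For smooth uniformly convex $K$, this follows from a Liouville theorem in a half-space \cite[Lemma 2.1]{FZ2026}, whose proof uses the linearized equation. We use tangential translations instead. They give only convergence in measure, which is enough.

\begin{prop}\label{blowup}
Every sequence $t_j\to0$ has a subsequence along which, for $\mu$-a.e. $x$,
$$u_{x,t_j}(y)\to U_x(y):=\frac{\cc}{H(-\nu_x)}(-y\cdot\nu_x)_+\qquad\text{locally uniformly in }y .$$
\end{prop}

\begin{proof}
Let $x\in\partial^*\Omega$ and $z_{x,t}(y)=z(x+ty)$. By a \emph{blow-up} at $x$ we mean a limit $(v,\zeta)$ of $(u_{x,t},z_{x,t})$ along a sequence $t\to0$, locally uniform in the first component and weak-$*$ in $L^\infty$ in the second. Every sequence $t\to0$ has a subsequence which gives a blow-up. By De Giorgi's structure theorem \cite[Chapter 15]{M2012},
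\begin{equation}\label{half space}
v=0\ \text{ and }\ \zeta=0\ \text{ in }\{y\cdot\nu_x>0\},\qquad\Div\zeta=\cc^{p-1}H(-\nu_x)\,\Hn|_{\nu_x^\perp}.
\end{equation}
In particular, $\limsup_{t\to0}u(x\pm te)/t\le C|e\cdot\nu_x|$ for every $e\in\R^n$.

\medskip\noindent\emph{Step 1: Translations.}
Write $\delta_hf=f(\cdot+h)-f$ and $G_h=\mathcal B(Du(\cdot+h),z)$. By \eqref{fenchel},
$$0\le G_h\le G_h+\mathcal B(Du,z(\cdot+h))=\delta_hz\cdot D\delta_hu .$$
Let $0\le\eta\in C_c^1(\R^n)$. We test \eqref{test} and its translate with $\eta\,\delta_hu$, and subtract. Since $u=0$ on $\partial^*\Omega$,
\begin{align*}
\int\eta\,\delta_hz\cdot D\delta_hu\,dx={}&\int\delta_hu\,\bigl(\eta\,\delta_h\one_\Omega-\delta_hz\cdot D\eta\bigr)\,dx\\
&+\int\bigl(\eta(x)u(x+h)+\eta(x-h)u(x-h)\bigr)\,d\mu(x).
\end{align*}
The first integral on the right is $o(|h|)$, because $|\delta_hu|\le C|h|$ and translations are continuous in $L^1$. By Fatou's lemma,
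\begin{equation}\label{gap}
\limsup_{t\to0}\frac1t\int\eta\,G_{te}\,dx\le C\int\eta\,|e\cdot\nu|\,d\mu .
\end{equation}
In particular $\int G_{te}\,dx=O(t)$, since $G_{te}$ vanishes outside a fixed bounded set.

\medskip\noindent\emph{Step 2: Tangential directions.}
Fix $0\le\omega\in C_c^1(\R^n)$. For $x\in\partial^*\Omega$ and $t\le1$, set
$$g_t(x,e)=\int\omega(y)\,\mathcal B\bigl(Du_{x,t}(y+e),z_{x,t}(y)\bigr)\,dy=t^{-n}\int\omega\Bigl(\frac{y-x}t\Bigr)G_{te}(y)\,dy .$$
By Fubini's theorem and \eqref{upper}, $\int\eta\,g_t(\cdot,e)\,d\mu\le C_\omega t^{-1}\int(\eta+C_{\eta,\omega}t)\,G_{te}\,dx$. So \eqref{gap} gives
\begin{equation}\label{gap 2}
\limsup_{t\to0}\int\eta(x)\,g_t(x,e)\,d\mu(x)\le C_\omega\int\eta\,|e\cdot\nu|\,d\mu .
\end{equation}
As $g_t$ is uniformly bounded, \eqref{gap 2} extends to characteristic functions $\eta$ of Borel sets, by approximation in $L^1(\mu)$. Next, an integration by parts gives
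\begin{equation}\label{g formula}
g_t(x,e)=\int\omega(y-e)\,V(Du_{x,t}(y))\,dy+\int\omega\,V^*(z_{x,t})\,dy+\int u_{x,t}(\cdot+e)\,d\bigl(\Div(\omega z_{x,t})\bigr).
\end{equation}
The measures $\Div(\omega z_{x,t})$ have bounded mass by \eqref{upper}. Hence $g_t(x,\cdot)$ is Lipschitz, uniformly in $x$ and $t$. Let $e(x)$ be a bounded Borel field with $e(x)\cdot\nu_x=0$. Approximating it uniformly by simple fields and using \eqref{gap 2}, we obtain
$$g_t(x,e(x))\to0\qquad\text{in }L^1(\mu)\text{ as }t\to0 .$$

We apply this to the fields $e(x)=\pi_xq$, where $q\in\mathbb Q^n$ and $\pi_x$ is the orthogonal projection onto $\nu_x^\perp$, and to countably many $\omega$ whose positivity sets cover $\R^n$. Passing to a subsequence of $t_j$, we may assume that all these convergences hold at $\mu$-a.e. $x$. Fix such a point, and let $(v,\zeta)$ be a blow-up along any further subsequence. It suffices to show that $v=U_x$.

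The first two terms of \eqref{g formula} are lower semicontinuous along this subsequence, and the third converges. Hence
\begin{equation}\label{tangential}
\mathcal B\bigl(Dv(y+e),\zeta(y)\bigr)=0\qquad\text{for a.e. }y
\end{equation}
for every $e\in\pi_x\mathbb Q^n$. By continuity of translations in $L^1_\loc$, this holds for every $e\in\nu_x^\perp$.

\medskip\noindent\emph{Step 3: Averaging.}
Choose coordinates $y=(y',y_n)$ with $-\nu_x=e_n$. By \eqref{tangential} and Fubini's theorem, $\mathcal B(Dv(y',s),\zeta(y'',s))=0$ for a.e. $(y',y'',s)$. Let $\zeta_\rho(s)$ be the mean of $\zeta(\cdot,s)$ over $\{|y''|<\rho\}$, and let $\bar\zeta$ be a weak-$*$ limit of $\zeta_\rho$ in $L^\infty(0,\infty)$ along a sequence $\rho\to\infty$. By convexity in the second variable,
\begin{equation}\label{averaged}
\mathcal B\bigl(Dv(y),\bar\zeta(y_n)\bigr)=0\qquad\text{for a.e. }y\text{ with }y_n>0 .
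\end{equation}
Test the equation in \eqref{half space} with $\phi(y_n)\min\{(\rho-|y'|)_+,1\}$, where $\phi\in C_c^1(\R)$. Dividing by $\rho^{n-1}$ and letting $\rho\to\infty$, we find
$$\bar\zeta\cdot e_n=\cc^{p-1}H(e_n)\qquad\text{a.e. in }(0,\infty).$$

Since $0\le v(\cdot,s)\le Cs$, the means of $Dv(\cdot,s)$ over $\{|y'|<\rho\}$ have tangential components which tend to zero as $\rho\to\infty$. For a.e. $s>0$ they therefore have a limit point $\alpha e_n$. By \eqref{averaged} and convexity in the first variable, $\mathcal B(\alpha e_n,\bar\zeta(s))=0$. Then \eqref{fenchel} gives
$$\alpha\,\cc^{p-1}H(e_n)=H(\alpha e_n)^p=H_*(\bar\zeta(s))^{p'}>0 .$$
Thus $\alpha=\cc/H(e_n)$ and $H_*(\bar\zeta(s))^{p'}=\cc^p$. Returning to \eqref{averaged}, we get
$$\bar\zeta(y_n)\cdot Dv(y)=\cc^p=\bar\zeta(y_n)\cdot DU_x(y)\qquad\text{for a.e. }y\text{ with }y_n>0 .$$
The map $(y',s)\mapsto(y',0)+\int_0^s\bar\zeta$ is a bi-Lipschitz bijection of the upper half-space, because $\bar\zeta$ is bounded and $\bar\zeta\cdot e_n$ is a positive constant. In these coordinates $v-U_x$ does not depend on $s$, and it vanishes at $s=0$. Hence $v=U_x$.
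\end{proof}

\section{Proof of Theorems~\ref{main thm} and~\ref{main thm 2}}\label{sec proof}

We begin with the Pohozaev identity, in the form needed for Weinberger's argument.

\begin{lem}\label{Pohozaev}
If $H(Du)\le\cc$ a.e., then $\displaystyle\int_\Omega P\,dx=\frac{\cc^p}p|\Omega|$.
\end{lem}

\begin{proof}
Let $\lambda=1\pm t$ with $t>0$ small, $u_\lambda(x)=u(x/\lambda)$, and $f=(\cc^p-H(Du)^p)\one_\Omega\ge0$. We first show that
\begin{equation}\label{sliver}
\int_{\Omega\setminus\lambda\Omega}f\,dx=o(t).
\end{equation}
Consider the cubes $Q$ of a grid of side $t$ which meet $\Omega$. Since $\Omega$ is bounded, there is $R\ge1$, independent of $t$, such that the ball $B_Q$ of radius $Rt$ concentric with $Q$ contains $Q\cup\lambda^{-1}Q$. The set $S_Q=Q\cap\Omega\setminus\lambda\Omega$ satisfies $S_Q\subset B_Q\cap\Omega$ and $\lambda^{-1}S_Q\subset B_Q\setminus\Omega$. By the relative isoperimetric inequality, $|S_Q|\le Ct\,\mu(B_Q)$.

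We have $H(DU_x)=\cc$ on $\{y\cdot\nu_x<0\}$. So Proposition~\ref{blowup} and the lower semicontinuity of $\int H(Dv)^p$ show that $t^{-n}\int_{B_{2Rt}(x)}f\to0$ in $\mu$-measure. Also, $t^{1-n}\mu(B_t(x))$ has a positive limit for $x\in\partial^*\Omega$. Hence, for fixed $\tau>0$, the sets
$$E_t=\Bigl\{x\in\partial^*\Omega\colon\int_{B_{2Rt}(x)}f\,dy\le\tau t\,\mu(B_t(x))\Bigr\}$$
satisfy $\mu(\R^n\setminus E_t)\to0$. If $B_Q$ meets $E_t$, then $\int_{S_Q}f\le\tau t\,\mu(2B_Q)$. Otherwise $\int_{S_Q}f\le Ct\,\mu(B_Q\setminus E_t)$. The balls $2B_Q$ have bounded overlap and $\tau$ is arbitrary, so summing over $Q$ proves \eqref{sliver}.

The function $\mathcal B(Du_\lambda,z)=V(Du_\lambda)-V(Du)-z\cdot(Du_\lambda-Du)$ is nonnegative. It equals $\frac1pH(Du_\lambda)^p$ a.e. on $\lambda\Omega\setminus\Omega$, and $\frac1{p'}H(Du)^p$ a.e. on $\Omega\setminus\lambda\Omega$. Using \eqref{sliver} for $\lambda$ and for $1/\lambda$, and $|\lambda\Omega\setminus\Omega|\to0$, we get
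\begin{equation}\label{lower}
\int\mathcal B(Du_\lambda,z)\,dx\ge\frac{\cc^p}p|\lambda\Omega\setminus\Omega|+\frac{\cc^p}{p'}|\Omega\setminus\lambda\Omega|-o(t).
\end{equation}
On the other hand, $\int_{\R^n\setminus\Omega}u_\lambda\le Ct|\lambda\Omega\setminus\Omega|=o(t)$, so \eqref{test} gives
\begin{equation}\label{exact}
\int\mathcal B(Du_\lambda,z)\,dx=\int\bigl(V(Du_\lambda)-u_\lambda\bigr)\,dx-\int\bigl(V(Du)-u\bigr)\,dx+\int u_\lambda\,d\mu+o(t).
\end{equation}
By Proposition~\ref{blowup}, the bounded functions $u_\lambda(x)/t$ converge to $U_x(\mp x)$ in $\mu$-measure. Therefore
\begin{equation}\label{boundary term}
\int u_\lambda\,d\mu=\cc^pt\int_{\partial^*\Omega}(\pm x\cdot\nu)_+\,d\Hn+o(t)\le\cc^p|\lambda\Omega\setminus\Omega|+o(t).
\end{equation}
The last inequality holds because, for every smooth $0\le\eta\le1$,
$$|\lambda\Omega\setminus\Omega|\ge\int_{\lambda\Omega}\eta\,dx-\int_\Omega\eta\,dx=\pm t\int_{\partial^*\Omega}\eta\,x\cdot\nu\,d\Hn+o(t).$$

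Combining \eqref{lower}, \eqref{exact} and \eqref{boundary term}, we see that the smooth function
$$J(\lambda)=\int\bigl(V(Du_\lambda)-u_\lambda\bigr)\,dx+\frac{\cc^p}{p'}|\lambda\Omega|=\lambda^{n-p}\int V(Du)\,dx-\lambda^n\int u\,dx+\lambda^n\frac{\cc^p}{p'}|\Omega|$$
satisfies $J(1\pm t)\ge J(1)-o(t)$. Hence $J'(1)=0$. Together with \eqref{energy}, this gives
$$\frac{n\cc^p}{p'}|\Omega|=n\int u\,dx-(n-p)\int V(Du)\,dx=n(p-1)\int_\Omega P\,dx,$$
as claimed.
\end{proof}

The next lemma treats the equality case without second derivatives.

\begin{lem}\label{equality}
Suppose that $P\le\kappa M$ a.e. Let $u(x_0)=M$, and define $\cc_1>0$ by $\cc_1^p/p=\kappa M$. Then $u=T_{x_0,\cc_1}$ in $W:=W_{x_0,\cc_1}$. Moreover, $\Hn(\partial W\setminus\partial^*\Omega)=0$ and $\cc_1\le\cc$.
\end{lem}

\begin{proof}
Define a continuous function $\rho\ge0$ by $M-u=\frac n{p'}(\rho/n)^{p'}$. The hypothesis reads $H(Du)\le(\rho/n)^{p'-1}$. Hence $H_*(z)\le\rho/n$ a.e., and $H(-D\rho)\le1$ a.e. in the open set $\{\rho>0\}$. Applying the latter to the Lipschitz functions $\max\{\rho,\epsilon\}$, and using $\rho(x_0)=0$, we get
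$$\rho(x)\le d(x):=H_*(x_0-x).$$
Since $M=n\cc_1^p/p'$, it follows that $u\ge T_{x_0,\cc_1}>0$ in $W=\{d<r\}$, where $r=n\cc_1^{p-1}$. Thus $W\subset\Omega$ and $\mu(W)=0$.

The function $\varphi=(r-d)_+$ has $H(D\varphi)=1$ a.e. in $W$. By \eqref{test},
$$\frac{r|W|}{n+1}=\int_W\varphi\,dx=\int_Wz\cdot D\varphi\,dx\le\int_W\frac\rho n\,dx\le\int_W\frac dn\,dx=\frac{r|W|}{n+1}.$$
So $\rho=d$ in $W$, which is the first assertion.

Now apply \eqref{mu eps} both to $u$ and to the solution $T_{x_0,\cc_1}=u\one_W$. This gives
$$\cc_1^{p-1}H(-\nu_W)\,\Hn|_{\partial W}\le\mu .$$
Therefore $\Hn$-a.e. point of $\partial W$ lies in $\partial^*\Omega$. Since $W\subset\Omega$, the two normals agree on $\partial^*W\cap\partial^*\Omega$, and so $\cc_1\le\cc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main thm 2}]
Let $(u,z)$ be a solution. Since $U_x\le\cc H_*$, Proposition~\ref{blowup} shows that Proposition~\ref{P bound} applies with $\ell=\cc$. Thus $P\le\max\{\cc^p/p,\kappa M\}$. If $\kappa M>\cc^p/p$, then Lemma~\ref{equality} would apply with $\cc_1>\cc$, contrary to its conclusion. Hence $\kappa M\le\cc^p/p$ and $P\le\cc^p/p$. In particular $H(Du)\le\cc$, and Lemma~\ref{Pohozaev} gives
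$$P=\frac{\cc^p}p\qquad\text{a.e. in }\Omega .$$

Let $O$ be a component of $\Omega=\{u>0\}$, and let $M_O=u(x_O)$ be the maximum of $u$ in $O$. For $0<s<M_O$, testing \eqref{test} with $(u-s)_+\one_O$ gives
$$(\cc^p-p\kappa M_O)\,|O\cap\{u>s\}|\le\int_{O\cap\{u>s\}}H(Du)^p\,dx\le(M_O-s)\,|O\cap\{u>s\}| .$$
Letting $s\to M_O$, we find $\kappa M_O\ge\cc^p/p\ge\kappa M$. Hence $M_O=M$, and Lemma~\ref{equality} applies at $x_O$ with $\cc_1=\cc$. Thus $u=T_{x_O,\cc}$ in $W_{x_O,\cc}$. As $u$ vanishes on the boundary of this set, $O=W_{x_O,\cc}$.

There are finitely many components, because $|\Omega|<\infty$. The set $\Omega$ has density $1$ at $\Hn$-a.e. point common to the boundaries of two components. By Lemma~\ref{equality}, $\Hn$-a.e. such point also lies in $\partial^*\Omega$. So these intersections are $\Hn$-null. The perimeter of $\Omega$ is then the sum of the perimeters of its components, and an indecomposable $\Omega$ has only one.

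Conversely, if $\Omega$ is a union as in the statement, then $u=\sum_iT_{x_i,\cc}$ and $z=\frac1n\sum_i(x_i-x)\one_{W_{x_i,\cc}}$ solve \eqref{system}.
\end{proof}

Theorem~\ref{main thm} is the case in which $p=2$ and $K$ is the closed unit ball.

\appendix

\section{Proof of Lemma~\ref{approx}}\label{app approx}

Approximate $K$ by smooth convex bodies with positive curvature \cite[Section 3.3]{S1993}, and let $H_k$ be their Wulff potentials. Then $H_k^p$ is smooth with positive definite Hessian away from the origin. Let $V_k=\frac1pH_k^p$ outside $B_{1/k}$. Inside $B_{1/k}$, let $V_k$ be a regularized maximum of $\frac1pH_k^p$ and $\alpha(1+|\xi|^2)$ which agrees with the true maximum where the two differ by at least $\alpha/2$. For small $\alpha>0$, it equals the first function near $\partial B_{1/k}$ and the second near the origin. This gives (a).

For (b), fix $\sigma\in(0,1)$ and set
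$$\bar u=(1-\sigma)^{\frac1{p-1}}u+\sigma,\qquad\bar z=(1-\sigma)z\in\partial V(D\bar u).$$
Their mollifications at scale $1/k$ satisfy $\bar u_k\ge\sigma$ and $\Div\bar z_k\ge\sigma-1$. Let $\Gamma(s)=\sqrt{1+s^2}-1$, and let $\chi$ be as in Section~\ref{sec P}. Define
$$q_k^0(x,s)=\Div\bar z_k(x)+\sigma\Gamma'(s-\bar u_k(x)),\qquad q_k(x,s)=\chi(s/\sigma)\bigl(1+q_k^0(x,s)\bigr)-1 .$$
Then $-1\le q_k\le q_k^0$, with $q_k=q_k^0$ for $s\ge\sigma$ and $q_k=-1$ for $s\le0$. Since $\bar u_k\ge\sigma$,
$$Q_k(x,s):=\int_{\bar u_k(x)}^sq_k(x,\tau)\,d\tau\ge(s-\bar u_k)\Div\bar z_k+\sigma\Gamma(s-\bar u_k).$$
An integration by parts shows that $\int_\T\bigl(V_k(Dv)+Q_k(x,v)\bigr)\,dx$ is coercive on $W^{1,p}(\T)$. Let $u_{k,\sigma}$ be a minimizer. It solves
$$\Div DV_k(Du_{k,\sigma})=q_k(x,u_{k,\sigma})\ge-1 .$$
For fixed $k$, the function $q_k$ is smooth and bounded, and $D^2V_k(\xi)$ is comparable to $(1+|\xi|)^{p-2}\,\mathrm{Id}$. So $u_{k,\sigma}$ has a H\"older continuous gradient by \cite{T1984}, and it is smooth by Schauder theory. At a minimum point of $u_{k,\sigma}$ the left side of the equation is nonnegative, which forces $u_{k,\sigma}>0$.

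Comparing $u_{k,\sigma}$ with the competitor $\bar u_k$, we obtain
$$\int_\T\bigl(V_k(Du_{k,\sigma})-V_k(D\bar u_k)-\bar z_k\cdot(Du_{k,\sigma}-D\bar u_k)\bigr)\,dx+\sigma\int_\T\Gamma(u_{k,\sigma}-\bar u_k)\,dx\le0 .$$
As $k\to\infty$, we have $\bar u_k\to\bar u$ in $W^{1,p}$ and $\bar z_k\to\bar z$ in $L^{p'}$. Hence $u_{k,\sigma}$ is bounded in $W^{1,p}(\T)$. By \eqref{Vk}, the first integral differs by $o(1)$ from $\int_\T\mathcal B(Du_{k,\sigma},\bar z)\,dx\ge0$. Thus the second integral tends to zero, and Rellich's theorem gives $u_{k,\sigma}\to\bar u$ in $L^p(\T)$. It remains to take $u_k=u_{k,\sigma_k}$ with $\sigma_k\to0$ slowly enough. \qed

\section{Sharpness in the plane}\label{app sharp}

The planar counterexamples of \cite[Theorem 1.2]{Z2026} are Jordan domains of Duren--Shapiro--Shields type. The derivative of their conformal map is a singular inner function times a bounded outer function, so the next proposition applies to them. Consequently, Theorem~\ref{main thm} fails for $n=2$ if $\log\Theta$ is only assumed to lie in weak $L^1$.

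\begin{prop}
Let $\phi$ be a conformal map from the unit disk $\mathbb D$ onto a Jordan domain $\Omega$, with $|\phi'|\le\Lambda$. Then $\mathscr H^1(\{x\in\partial^*\Omega\colon\log\Theta(x)>s\})\le C/s$ for all $s>0$.
\end{prop}

\begin{proof}
The function $h=\log(\Lambda/|\phi'|)$ is harmonic and nonnegative, so its radial maximal function is in weak $L^1$. Thus the set $E_s=\{\xi\in\partial\mathbb D\colon\sup_{r<1}h(r\xi)\le s\}$ satisfies $\mathscr H^1(\partial\mathbb D\setminus E_s)\le C/s$. As $\phi$ is Lipschitz on $\overline{\mathbb D}$, also $\mathscr H^1(\partial\Omega\setminus\phi(E_s))\le C/s$.

Given $x$ and $r\le1$, let $\xi_1,\dots,\xi_N$ be a maximal $r$-separated subset of $E_s\cap\phi^{-1}(B_r(x))$. The disks of radius $r/8$ centered at the points $(1-r/2)\xi_i$ are disjoint and lie in $\mathbb D$. Their images are disjoint subsets of $B_{(1+\Lambda)r}(x)$. Each image has area at least $\pi(r/8)^2\Lambda^2e^{-2s}$, by subharmonicity of $|\phi'|^2$. Hence $N\le Ce^{2s}$, and
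$$\mathscr H^1(\phi(E_s)\cap B_r(x))\le C_2e^{2s}r .$$
If $\Theta(x)>2C_2e^{2s}$, there is therefore a ball centered at $x$ in which more than half of the length of $\partial\Omega$ lies outside $\phi(E_s)$. Besicovitch's covering theorem gives $\mathscr H^1(\{\Theta>2C_2e^{2s}\})\le C/s$. Since $\mathscr H^1(\partial\Omega)<\infty$, the proposition follows.
\end{proof}

\end{document}
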